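\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\SX}{\mathscr{X}}
\newcommand{\SW}{\mathscr{W}}
\newcommand{\SF}{\mathscr{F}}
\newcommand{\sHom}{\mathscr{H}om}
\newcommand{\Calk}{\mathrm{Calk}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The Chord Conjecture in Cosphere Bundles via Sheaf Quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Arnold's chord conjecture for Legendrian spheres in the cosphere bundle of every closed manifold. We also prove it for all closed Legendrians in the cosphere bundle of a compact homogeneous space, and of any closed simply connected manifold whose mod 2 loop space homology grows polynomially. The contact form and the Legendrian isotopy class are arbitrary. We show that a Legendrian with no Reeb chords is the singular support of a sheaf of microlocal rank one with infinite dimensional stalks, and then exclude this sheaf using the topology of the base.
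\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context of the chord conjecture}
The purpose of this paper is to produce Reeb chords by means of sheaf quantization. A Reeb chord of a Legendrian $\Lambda$ is a Reeb trajectory of positive length with both endpoints on $\Lambda$. Arnold's chord conjecture \cite{Arnold}, in its usual general form, predicts that a closed Legendrian in a closed contact manifold has a Reeb chord for every contact form.

Hutchings and Taubes proved the conjecture in dimension three \cite{HT}. In higher dimensions, Mohnke proved it for boundaries of subcritical Stein domains \cite{Mohnke}, and Zhou for boundaries of Liouville domains with vanishing symplectic cohomology \cite{Zhou}. Cotangent bundles of closed manifolds do not satisfy this hypothesis. For the cosphere bundle $T^{*,\infty}M$ of an arbitrary closed manifold, Bro\'ci\'c, Cant and Shelukhin treated Legendrians isotopic to conormal bundles \cite{BCS}. Zhou treated aspherical Legendrians in the presence of a semi-dilation, and Legendrians with $\pi_2(\Lambda)=0$ when $\pi_2(M)\to H_2(M)$ is nonzero \cite{Zhou}. For Legendrians with exact fillings see \cite{RitterTQFT,Rabah}. We also recall work of Bro\'ci\'c and Cant on tori and some other bases with circle symmetry, and we claim no priority for those cases.

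In microlocal sheaf theory, the absence of Reeb chords is the hypothesis under which one can construct sheaves. Guillermou \cite{Gui} builds a sheaf on two nearby copies of a chord-free Legendrian in a 1-jet bundle, and then moves one copy away by the Reeb flow. Li \cite{Li} extends this to the Legendrian lifts of Lagrangian cobordisms. The last step depends on the 1-jet bundle, where the second copy leaves every compact set. In \cite[Section 3.5.3]{Li} it is suggested that the colimits of Kuo \cite{Kuo} might replace it in other contact manifolds. We carry out such a construction in cosphere bundles, where the second copy has nowhere to escape, and show that in many cases the resulting sheaf cannot exist.

\subsection{Existence of Reeb chords}
Let $M$ be a closed connected manifold of dimension $n\geq2$. Fix any contact form for the standard contact structure on $T^{*,\infty}M$.

\begin{theorem}\label{thm:sphere}
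If $n\geq 3$, then every Legendrian homotopy sphere in $T^{*,\infty}M$ has a Reeb chord.
\end{theorem}

The case $n=2$ is contained in \cite{HT}. In our second theorem the hypothesis is on the base, and there is none on the Legendrian.

\begin{theorem}\label{thm:elliptic}
Suppose that a finite cover of $M$ is homotopy equivalent to $T^d\times M'$, where $d\geq0$ and $M'$ is a simply connected finite complex such that $\dim H_j(\Omega M';\bF_2)$ grows at most polynomially in $j$. Then every closed Legendrian in $T^{*,\infty}M$ has a Reeb chord. This applies to all homogeneous spaces and biquotients of compact Lie groups.
\end{theorem}

Theorem \ref{thm:sphere} rests on two general criteria. We write $f:\Lambda\to M$ for the front projection, and say that $\Lambda$ has Maslov data if its Maslov class and its relative second Stiefel--Whitney class vanish.

\begin{theorem}\label{thm:criteria}
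A closed connected Legendrian $\Lambda\subset T^{*,\infty}M$ has a Reeb chord in each of the following cases.
\begin{enumerate}
\item The group $\pi_1(M)$ is infinite, the subgroup $f_*\pi_1(\Lambda)$ is finite, and the Maslov class of $\Lambda$ vanishes.
\item For some $r\geq2$, the image of $\pi_r(M)\to H_r(M;\bQ)$ is not contained in $f_*H_r(\Lambda;\bQ)$, and either $r=2$ or $\Lambda$ has Maslov data.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove the conjecture for all pairs $(M,\Lambda)$. For instance, we obtain no chord when $M$ is hyperbolic and $\pi_1(\Lambda)\to\pi_1(M)$ is surjective.
\end{remark}

\subsection{Sheaf quantization in cosphere bundles}
All the proofs begin with a version of the following result. Real analyticity can always be arranged by a contact isotopy.

\begin{theorem}\label{thm:quant-intro}
Let $R=\bF_2[u^{\pm1}]$ with $|u|=1$, and let $\Lambda\subset T^{*,\infty}M$ be a closed connected real analytic Legendrian with no Reeb chords. Then there is a sheaf $G$ of $R$-modules of microlocal rank one with $SS^\infty(G)=\Lambda$, which has no nonzero morphism to a locally constant sheaf. It satisfies
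$$Hom(G,G)\simeq C^*(\Lambda;R),$$
and all its stalks have infinite rank.
\end{theorem}

Modulo perfect complexes, $G$ is a nonzero local system on $M$. This way of looking at infinity comes from Efimov \cite{Efimov}. For Theorem \ref{thm:elliptic} we show that central elements of $H_*(\Omega M)$ force this local system to vanish. For Theorem \ref{thm:criteria}(2) we twist the coefficients so that there are no nonzero local systems. This is modelled on the vanishing of twisted symplectic cohomology found by Ritter \cite{RitterNov} and Albers--Frauenfelder--Oancea \cite{AFO}, which concerns $r=2$ and underlies the result of Zhou quoted above. We reach all degrees using stable cohomotopy and Dyer--Lashof operations. For Theorem \ref{thm:criteria}(1) we tensor together the sheaves of two distant lifts of $\Lambda$ to the universal cover.

\section{Preliminaries on Microlocal Sheaves}

This section fixes conventions and states the results that we take from the literature.

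\subsection{Conventions}
Up to sign, a contact form is a positive function $H$ on $T^*M\setminus M$ which is homogeneous of degree one. We extend $H$ by zero to the zero section. The Reeb flow $\varphi_t$ is the Hamiltonian flow of $H$. It lifts to any connected cover $N\to M$.

The Legendrian $\Lambda\subset T^{*,\infty}N$ will be compact and connected, and will be a component of the preimage of a Legendrian in $T^{*,\infty}M$. Put $\Lambda_t=\varphi_t(\Lambda)$. Thus $\Lambda$ is chord-free exactly when the $\Lambda_t$ are pairwise disjoint, and this property passes to covers. Since all contact forms are allowed, we may move the Legendrian and the form together by a contact isotopy of $T^{*,\infty}M$. We therefore assume that $\Lambda$ is real analytic \cite{CE} with finite-to-one front projection. Fix a subanalytic triangulation of $N$ whose conormals contain $\Lambda$.

Let $R$ be a nonzero $E_\infty$-algebra over a field $\Bbbk$, and let $Sh(N)$ be the stable $\infty$-category of sheaves of $R$-modules. We use the singular support estimates of \cite{KS} in this setting; see \cite{RS,NS,Kuo}. Sheaves with singular support in a given closed set are stable under colimits. \emph{Constructible} means subanalytically constructible with perfect stalks. Write $DF=\sHom(F,R)$, so that $SS(DF)\subset-SS(F)$. By \cite[Proposition 5.4.14]{KS}, if $Q$ is constructible and $SS^\infty(Q)\cap SS^\infty(F)=\varnothing$, then
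\begin{equation}\label{eq:dual}
DQ\otimes F\xrightarrow{\ \sim\ }\sHom(Q,F).
\end{equation}

\subsection{Contact isotopies and continuation maps}
Let $\SX$ be a sheaf on $N\times I$, where $I$ is an interval, with $SS(\SX)\subset\{\tau\leq0\}$. Here $\tau$ is dual to $t\in I$. Denote its slices by $\SX_t$ and the projection to $N$ by $p$. The microlocal Morse lemma gives $p_!(\SX_{N\times(s,t]})=0$, and hence
\begin{equation}\label{eq:cont}
p_!(\SX_{N\times(s,t)})[1]\simeq\SX_t.
\end{equation}
Enlarging $t$ defines continuation maps $\SX_t\to\SX_{t'}$ for $t\leq t'$, with fiber $p_!(\SX_{N\times[t,t')})$. If all of them are invertible, then $\SX$ is pulled back from $N$.

Let $(\psi_b)_{b\in B}$ be a smooth family of contactomorphisms of $T^{*,\infty}N$ containing the identity. For $v\in T_bB$, let $h_v$ be its homogeneous Hamiltonian in the direction $v$. The \emph{movie} of a closed set $\Sigma\subset T^{*,\infty}N$ consists of the zero section of $T^*(N\times B)$ and the points $(x,\xi;b,\beta)$ with $(x,\xi)$ in the cone over $\psi_b(\Sigma)$ and $\beta(v)=-h_v(x,\xi)$.

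\begin{theorem}[Guillermou--Kashiwara--Schapira {\cite[Proposition 3.12, Remark 3.9]{GKS}}]\label{thm:gks}
If $B$ is a contractible manifold, then restriction to any $b\in B$ is an equivalence from sheaves with singular support in the movie of $\Sigma$ to $Sh_{\psi_b(\Sigma)}(N)$.
\end{theorem}

In particular, every $F\in Sh(N)$ extends uniquely to a sheaf on $N\times\bR$ with singular support in
$$Z=\{\tau=-H(x,\xi)\}.$$
We call it the movie of $F$. Its slices are written $T_tF$, and its continuation maps $c_t:F\to T_tF$. Every nonzero covector in $Z$ has both $\xi\neq0$ and $\tau<0$.

\begin{lemma}\label{lem:constant}
Let $\Sigma$ be a closed set disjoint from $\Lambda_t$ for all $t\in I$. Let $\SX\in Sh(N\times I)$ have singular support in the union of the Reeb movie of $\Lambda$ and the constant movie of $\Sigma$. Then for $S\in Sh_\Sigma(N)$, the continuation maps of $\SX$ induce isomorphisms on $Hom(-,S)$ and $Hom(S,-)$.
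\end{lemma}
\begin{proof}
Choose compactly supported functions $\chi_t$ equal to $1$ near $\Lambda_t$ and to $0$ near $\Sigma$. The flow of $\chi_tH$ moves $\Lambda_t$ as the Reeb flow does and fixes $\Sigma$. By Theorem \ref{thm:gks} for this flow, morphisms between a slice of $\SX$ and $S$ extend uniquely to morphisms between $\SX$ and $p^{-1}S$. The extensions commute with continuation maps, and those of $p^{-1}S$ are identities.
\end{proof}

Put $T_\infty F=\colim_{t\to\infty}T_tF$. The following facts are forms of results of Kuo \cite{Kuo}. We include the short proofs.

\begin{lemma}\label{lem:limits}
Let $F\in Sh(N)$.
\begin{enumerate}
\item The map $F\to\lim_{t\to0^+}T_tF$ is an isomorphism.
\item The map $F\to T_\infty F$ is the universal map from $F$ to a locally constant sheaf.
\item Suppose $T_\infty F=0$. If $Q$ is constructible with compact support and $g:Q\to F$, then $c_t\circ g=0$ for large $t$.
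\end{enumerate}
\end{lemma}
\begin{proof}
(1) The limit is the direct image of the restriction of the movie to $N\times(0,\epsilon)$, for any $\epsilon>0$. Its stalks are therefore the nearby cycles of the movie at $t=0$. These are the stalks of $F$ because $\pm dt\notin Z$.

(2) The movie of $T_\infty F$ has invertible continuation maps by cofinality. Its singular support therefore lies in $Z\cap\{\tau=0\}$, which is the zero section. If $E$ is locally constant, then $p^{-1}E$ is its movie. As in Lemma \ref{lem:constant}, $Hom(T_tF,E)\to Hom(F,E)$ is then an isomorphism for all $t$.

(3) The set $SS^\infty(Q)$ lies in a finite union of smooth Legendrians. The lengths of chords between two Legendrians are locally the critical values of a smooth function. By Sard's theorem there is $\epsilon>0$ such that $SS^\infty(Q)$ and $SS^\infty(T_\epsilon Q)$ are disjoint. By \eqref{eq:dual}, $c_\epsilon:Q\to T_\epsilon Q$ comes from a class in $\Gamma(N,DQ\otimes T_\epsilon Q)$. Hence $c_t\circ g$ comes from the image of this class in $\Gamma(N,DQ\otimes T_tF)$. Since $DQ$ has compact support, $\Gamma(N,DQ\otimes-)$ commutes with colimits, so the image vanishes for large $t$.
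\end{proof}

\subsection{Microsheaves and doubling}
The Kashiwara--Schapira stack $\mu Sh_\Lambda$ is a locally constant sheaf of categories on $\Lambda$ with stalk $\mathrm{Mod}_R$. A global object has \emph{rank one} if its stalks are shifts of $R$. By \cite[Theorem 11.5]{Gui}, such an object exists when $\Lambda$ has Maslov data. In characteristic $2$ the only obstruction is the Maslov class. If moreover $R$ contains $\bF_2[u^{\pm1}]$ with $|u|=1$, then there is no obstruction, since $R[1]\simeq R$.

\begin{theorem}[\cite{Gui,NS}, {\cite[Sections 4.1 and 4.4]{KL}}]\label{thm:double}
Let $\epsilon>0$ be small.
\begin{enumerate}
\item For every $A\in\mu Sh_\Lambda(\Lambda)$ there is $W\in Sh_{\Lambda\cup\Lambda_\epsilon}(N)$ whose microlocalization along $\Lambda$ is $A$.
\item If $N$ is closed and $F,G\in Sh_\Lambda(N)$, then there is an exact triangle
$$Hom(F,T_{-\epsilon}G)\to Hom(F,T_\epsilon G)\to\Gamma(\Lambda,\mu hom(F,G)).$$
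\end{enumerate}
\end{theorem}

The sheaf $W$ is glued from the sheaves $\fib(F\to T_\epsilon F)$, where $F$ runs over representatives of $A$ on small open subsets of $N$; see also \cite[Section 3.3]{Li}.

\subsection{Twisted coefficients}\label{sec:twist}
The following variant is needed only in Section \ref{sec:spherical}, where $N=M$. The group $BGL_1(R)$ acts on every $R$-linear category by tensor product. Thus a map $\theta:M\to B^2GL_1(R)$ twists every sheaf of $R$-linear categories on $M$, or on a space over $M$. A twisted sheaf is locally an ordinary sheaf. For twisted $Q$ and $F$, the sheaves $\sHom(Q,F)$ and $DQ\otimes F$ are untwisted. All local statements above therefore remain true, and only two global statements need comment.

We apply Theorem \ref{thm:gks} only to one-parameter isotopies and their compositions. For short times, the kernel of \cite{GKS} and its inverse are sheaves of $\Bbbk$-modules supported in a small neighbourhood of the diagonal. There the two pullbacks of $\theta$ are canonically identified. Hence these kernels act on twisted sheaves, remain inverse to each other, and satisfy the same local estimates. This is what the proof of Theorem \ref{thm:gks} uses. Longer isotopies are handled by subdividing.

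The local construction in Theorem \ref{thm:double}(1) is an $R$-linear morphism of sheaves of categories on $M$. It goes from $f_*\mu Sh_\Lambda$ to germs at $\epsilon=0$ of sheaves on $M\times\bR_{>0}$. Such a morphism can be twisted by $\theta$. Since $M$ is compact, a global germ is defined for all small $\epsilon$, which gives the twisted statement. Finally, the twist does not change $\mu Sh_\Lambda$ if $\theta\circ f$ is null-homotopic.

\section{Sheaf Quantization of Chord-Free Legendrians}

Throughout this section $\Lambda\subset T^{*,\infty}N$ is chord-free. Twisted coefficients are allowed unless we say otherwise. Our aim is the following theorem.

\begin{theorem}\label{thm:quant}
If $\mu Sh_\Lambda(\Lambda)$ has an object of rank one, then there is a sheaf $G$ of microlocal rank one with $SS^\infty(G)=\Lambda$ and $T_\infty G=0$.
\end{theorem}

\subsection{Removing the second copy}
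The Legendrians $\Lambda_t$ may accumulate anywhere as $t\to\infty$, even on $\Lambda$. The point of the next proposition is that they leave no singular support in the colimit. We see this by moving both copies of $\Lambda$ independently.

\begin{proposition}\label{prop:push}
Let $t>0$ and $W\in Sh_{\Lambda\cup\Lambda_t}(N)$. There is a morphism $W\to F$ with the following properties.
\begin{enumerate}
\item $SS^\infty(F)\subset\Lambda$, and $W\to F$ is a microlocal isomorphism along $\Lambda$.
\item $Hom(F,S)\to Hom(W,S)$ is an isomorphism whenever $SS^\infty(S)$ is disjoint from $\Lambda_b$ for all $b>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Cutting off $H$ near $\Lambda$ gives an isotopy $(\psi_b)_{b>0}$ with $\psi_t=\mathrm{id}$, which fixes $\Lambda$ and carries $\Lambda_t$ to $\Lambda_b$. Apply Theorem \ref{thm:gks} to the family $\varphi_a\circ\psi_{b-a}$. We obtain a sheaf $\SW$ on $N\times\{a<b\}$ with $\SW_{0,t}=W$. Write $\alpha,\beta$ for the variables dual to $a,b$. A nonzero covector in $SS(\SW)$ is of one of two types:
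\begin{equation}\label{eq:types}
(x,\xi)\in\Lambda_a,\ \ (\alpha,\beta)=(-H,0);\qquad (x,\xi)\in\Lambda_b,\ \ (\alpha,\beta)=(0,-H).
\end{equation}
Let $q(x,a,b)=(x,a)$, and define
$$\SF=q_!\SW[1]\in Sh(N\times\bR),\qquad F=\SF_0=\colim_{b\to\infty}\SW_{0,b}.$$
Property (2) follows from Lemma \ref{lem:constant} with $\Sigma=\Lambda\cup SS^\infty(S)$.

To prove (1), first exhaust $\{a<b\}$ by the strips $\{a<b<a+s\}$. By \eqref{eq:cont}, $\SF$ is the colimit of the restrictions of $\SW$ to $\{b=a+s\}$. By \eqref{eq:types} each of these has singular support in $Z$. Hence
\begin{equation}\label{eq:inZ}
SS(\SF)\subset Z.
\end{equation}

Next fix $b_0>0$. Over $N\times(-\infty,b_0)$ there is an exact triangle
\begin{equation}\label{eq:triangle}
\SW|_{b=b_0}\to\SF\to\mathscr{C},\qquad\mathscr{C}=q_!(\SW_{\{b\geq b_0\}})[1].
\end{equation}
The first two terms have singular support in $\{\alpha\leq0\}$, so the third does too. We claim that the continuation maps of $\mathscr{C}$ are invertible. Let $\SW_x$ be the restriction of $\SW$ to $\{x\}\times\{a<b\}$. It suffices to show that
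$$\Gamma_c(\square,\SW_x)=0\qquad\text{for }\ \square=[a,a')\times[b_0,b_1),\quad a<a'<b_0<b_1,$$
and then let $b_1\to\infty$. By \eqref{eq:types}, the restriction is non-characteristic and $SS(\SW_x)\subset\{\alpha\beta=0\}$. Also $SS(\Bbbk_\square)\subset\{\alpha\geq0,\beta\geq0\}$. The estimate for tensor products \cite[Corollary 6.4.5]{KS} shows that $SS(\SW_x\otimes\Bbbk_\square)$ avoids the open quadrant $\{\alpha<0,\beta<0\}$. This sheaf has compact support, so the microlocal Morse lemma for the function $-a-b$ shows that its cohomology vanishes. The claim follows.

Thus $\mathscr{C}$ is pulled back from $N$, and all covectors in $SS(\mathscr{C})$ have $\alpha=0$. By \eqref{eq:inZ}, no such nonzero covector lies in $SS(\SF)$. By \eqref{eq:triangle} they all belong to $SS(\SW|_{b=b_0})$, and are of the second type in \eqref{eq:types}. Restricting to $a=0$, we find that the cone of $\SW_{0,b_0}\to F$ has singular support in $\Lambda_{b_0}$. For $b_0=t$ this gives the microlocal isomorphism. It also gives $SS^\infty(F)\subset\Lambda\cup\Lambda_{b_0}$ for every $b_0$. The $\Lambda_{b_0}$ are pairwise disjoint, so $SS^\infty(F)\subset\Lambda$.
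\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Apply Theorem \ref{thm:double}(1) to a rank one object, and then Proposition \ref{prop:push}. This gives $F$ of microlocal rank one with $SS^\infty(F)=\Lambda$. By Lemma \ref{lem:limits}(2), the sheaf $G=\fib(F\to T_\infty F)$ has the required properties.
\end{proof}

\subsection{Properties of the quantization}
Let $K_t\subset N$ be the union of the fronts of the $\Lambda_s$ for $|s|\leq t$. It is compact.

\begin{proposition}\label{prop:props}
Let $G\in Sh_\Lambda(N)$ be nonzero with $T_\infty G=0$. For $t>0$ put $W_t=\fib(c_t:G\to T_tG)$.
\begin{enumerate}
\item The map $Hom(G,G)\to Hom(G,T_tG)$ is an isomorphism, and $Hom(T_tG,G)=0$.
\item $G=\colim_tW_t$, and $W_t$ is supported in $K_t$. If $E$ is locally constant near $K_t$, then $Hom(W_t,E)=0$.
\item $G$ is not a constructible sheaf with compact support.
\end{enumerate}
\end{proposition}
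\begin{proof}
By Lemma \ref{lem:constant}, both $Hom(G,T_tG)$ and $Hom(T_tG,G)$ are independent of $t>0$. Let $t\to0$ in the first, using Lemma \ref{lem:limits}(1), and $t\to\infty$ in the second. This proves (1).

The colimit formula in (2) holds because $T_\infty G=0$. For $x\notin K_t$ the movie of $G$ is locally constant near $\{x\}\times[0,t]$, so $(W_t)_x=0$. The last assertion in (2) is Lemma \ref{lem:constant} with $\Sigma=SS^\infty(E)$.

If (3) failed, then Lemma \ref{lem:limits}(3) with $g=\mathrm{id}$ would give $c_t=0$ for large $t$. By (1), $G$ would vanish.
\end{proof}

\begin{definition}
A sheaf which is locally constant on each simplex of our triangulation is \emph{Fredholm} if its generization maps have perfect cones. Equivalently, it is locally an extension of a constructible sheaf and a constant sheaf with arbitrary stalk.
\end{definition}

This property is preserved by $D$ and by extensions with locally constant sheaves. If a Fredholm sheaf has one perfect stalk, then it is constructible, since $N$ is connected. The cones of generization maps are built from finitely many microstalks by extensions and retracts \cite[Section 4]{GPS}. Hence the sheaf in Theorem \ref{thm:quant} is Fredholm.

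\begin{proof}[Proof of Theorem \ref{thm:quant-intro}]
Take the untwisted sheaf $G$ from Theorem \ref{thm:quant}. It has no nonzero morphism to a locally constant sheaf by Lemma \ref{lem:limits}(2). No stalk is perfect by Proposition \ref{prop:props}(3). Finally, Proposition \ref{prop:props}(1) and Theorem \ref{thm:double}(2) give $Hom(G,G)\simeq\Gamma(\Lambda,\mu hom(G,G))$. This is $C^*(\Lambda;R)$ because $G$ has microlocal rank one.
\end{proof}

\section{Local Systems Modulo Perfect Complexes}

In this section $N=M$. We prove Theorem \ref{thm:elliptic} and Theorem \ref{thm:criteria}(2). In both proofs we suppose that $\Lambda$ is chord-free.

Let $\Calk$ be the idempotent completion of $\mathrm{Mod}_R/\mathrm{Perf}_R$, and let $\mathcal{P}$ be the finite poset of simplices of the triangulation. Sheaves locally constant on each simplex are functors $\mathcal{P}\to\mathrm{Mod}_R$. The sheaf $G$ of Theorem \ref{thm:quant} is Fredholm, so its image $\overline{G}:\mathcal{P}\to\Calk$ inverts every arrow. Thus $\overline{G}$ is a local system on $M\simeq|\mathcal{P}|$ with values in $\Calk$. With twisted coefficients it is likewise a section of the local system of categories obtained by twisting $\Calk$. Proposition \ref{prop:props}(3) says that
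\begin{equation}\label{eq:nonzero}
\overline{G}\neq0.
\end{equation}

\subsection{Central elements of loop space homology}
Here $R=\bF_2[u^{\pm1}]$ and there is no twist. Using $u$, we regard all morphisms as having degree zero.

\begin{lemma}\label{lem:algebraic}
For every endomorphism $z$ of $\overline{G}$, there is a nonzero polynomial $w$ over $\bF_2$ such that $w(z)$ is zero on the stalks of $\overline{G}$.
\end{lemma}
\begin{proof}
Write $G$ as a filtered colimit of functors $Q_i:\mathcal{P}\to\mathrm{Perf}_R$. For simplices $\sigma,\sigma'$ we have
$$Hom_{\Calk}(G_\sigma,G_{\sigma'})=\colim_iHom(G_\sigma,(G/Q_i)_{\sigma'}).$$
Morphisms of functors on $\mathcal{P}$ are computed from these by a finite limit. Therefore $Hom(\overline{G},\overline{G})=\colim_iHom(G,G/Q_i)$. So $z=s^{-1}z'$ in $\Calk$, for some $z':G\to G/Q_i$, where $s:G\to G/Q_i$ is the quotient map.

By Lemma \ref{lem:limits}(3), for large $t$ we can write $c_t=h\circ s$ with $h:G/Q_i\to T_tG$. By Proposition \ref{prop:props}(1) there is $e:G\to G$ with $h\circ z'=c_t\circ e$. Thus
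$$h\circ(z'-s\circ e)=0.$$

Choose a generic point $x\in M$. The segment $\{x\}\times[0,t]$ crosses the front of the movie of $\Lambda$ finitely many times, transversely and one sheet at a time. To see this, take a regular value of $\Lambda\times\bR\to M$, and note that distinct sheets through a point have distinct conormals. Each crossing changes the stalk of the movie of $G$ by a shift of the microstalk $R$. Hence $c_t$ has perfect cone at $x$. So does $s$, and therefore $h_x$ is invertible in $\Calk$. It follows that $z_x=e_x$ in $\Calk$.

By Theorem \ref{thm:quant-intro}, $e$ lies in a finite dimensional $\bF_2$-algebra, so $w(e)=0$ for some $w\neq0$. Then $w(z)$ is zero at $x$, and hence at every point since $M$ is connected.
\end{proof}

Let $P\in Loc(M)$ corepresent the stalk at a point $x$. The degree zero cohomology of its stalk $P_x$ is the total homology $H_*(\Omega M;\bF_2)$. The lifting argument in the next lemma is that of Jones and McCleary \cite{JM}.

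\begin{lemma}\label{lem:center}
Suppose that $M\simeq T^d\times M'$ with $M'$ as in Theorem \ref{thm:elliptic}. Then there are natural endomorphisms $z_1,\dots,z_m$ of the identity functor of $Loc(M)$ such that $H^0(P_x)$ is a finitely generated $\bF_2[z_1,\dots,z_m]$-module.
\end{lemma}
\begin{proof}
By F\'elix--Halperin--Thomas \cite{FHT}, polynomial growth implies that $H_*(\Omega M';\bF_2)$ is a finitely generated module over a central polynomial subalgebra in finitely many variables. So
$$H_*(\Omega M;\bF_2)=\bF_2[\bZ^d]\otimes H_*(\Omega M';\bF_2)$$
is a finitely generated module over the subalgebra generated by finitely many homogeneous central elements $y_1,\dots,y_m$.

The natural endomorphisms of the identity of $Loc(M;\bF_2)$ are the sections of the local system of algebras $x\mapsto C_*(\Omega_xM;\bF_2)$. They are computed by a multiplicative spectral sequence with $E_2=H^*(M;H_*(\Omega M;\bF_2))$, which degenerates at $E_{n+1}$. The monodromy is conjugation, so $y_i$ defines a central element of $E_2$. In characteristic $2$, the square of a central element is a cycle for any derivation, and it is central on the next page. Thus $y_i^{2^n}$ survives, and we let $z_i$ be a lift of it, extended to $R$.
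\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
Passing to a finite cover and to a component of the Legendrian, we may assume that Lemma \ref{lem:center} applies. The category $Loc^c(M)$ of compact objects is freely generated by the corepresentatives of stalks. Hence $\overline{G}$ extends to an exact $R$-linear functor
$$V:Loc^c(M)^{\mathrm{op}}\to\Calk,\qquad V(P)=\overline{G}_x.$$
For $Q:\mathcal{P}\to\mathrm{Perf}_R$, the object $V(T_\infty Q)$ is the image of $Hom(Q,G)$ in $\Calk$. Indeed, both are exact functors of $Q$, and they agree on the constant sheaves on open stars, which generate.

In particular, let $X$ be a local system with perfect stalks. Then $V(X)$ is the image of $\Gamma(M,DX\otimes G)$. The dual of this module is $Hom(G,X\otimes\omega_M)$, which vanishes. Since $R$ is a graded field, $V(X)=0$.

Each $z_i$ acts on $V$, and hence on $\overline{G}$. By Lemma \ref{lem:algebraic}, some nonzero polynomial $w_i=w_i(z_i)$ acts by zero on $V(P)$. Define
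$$X_0=P,\qquad X_i=\mathrm{Cone}(w_i:X_{i-1}\to X_{i-1}).$$
The cohomology of the stalk of $X_m$ is a finitely generated $\bF_2[z_1,\dots,z_m]$-module on which every $w_i$ is nilpotent. It is therefore finite dimensional, and $V(X_m)=0$.

If $V(X_i)=0$, then $w_i$ is invertible on $V(X_{i-1})$. It is also nilpotent there, because $X_{i-1}$ is an iterated cone of copies of $P$. So $V(X_{i-1})=0$. By induction $V(P)=0$, contradicting \eqref{eq:nonzero}. The assertion on homogeneous spaces and biquotients is checked in Section \ref{sec:app}.
\end{proof}

\subsection{Twisting by a spherical class}\label{sec:spherical}
Write $QS^j=\Omega^\infty\Sigma^\infty S^j$, and let $\Bbbk[QS^j]$ be the $E_\infty$-algebra of chains on it.

\begin{proof}[Proof of Theorem \ref{thm:criteria}(2)]
By hypothesis there are $\alpha:S^r\to M$ and a class in $H^r(M;\bQ)$ which is nonzero on $\alpha$ and pulls back to zero on $\Lambda$. Stable cohomotopy of a finite complex is rationally cohomology. After multiplying by a nonzero integer we therefore obtain
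$$g:M\to QS^r$$
such that $g\circ f$ is null-homotopic and $g\circ\alpha$ has degree $d\neq0$.

We first choose a field $\Bbbk$ and a reduced class $y_0\in\widetilde{H}_*(\Omega^2S^r;\Bbbk)$ whose image $y\in H_*(QS^{r-2};\Bbbk)$ under $\Omega^2(g\circ\alpha)$ is not nilpotent.

If $r=2$, take $\Bbbk=\bF_2$ and $y_0=[1]-[0]$ in degree zero. Then $y=[d]-[0]\in\Bbbk[\bZ]$.

If $r\geq3$, take $\Bbbk=\bF_p$ for an odd prime $p\nmid d$. Multiplication by $d$ on $QS^{r-2}$ induces an automorphism of the homology ring, so it suffices to treat the standard map $\Omega^2S^r\to QS^{r-2}$. Let $\iota$ be the bottom class, of degree $r-2$. By \cite{CLM}, the class $\iota$ for even $r$, and the class $\beta Q^{(r-1)/2}\iota$ for odd $r$, is a polynomial generator of $H_*(QS^{r-2};\bF_p)$ which comes from $\Omega^2S^r$. This gives $y_0$.

Now let $R=\Bbbk[QS^{r-2}][y^{-1}]$, tensored with $\bF_2[u^{\pm1}]$ if $r=2$. This algebra is nonzero. The tautological infinite loop map $QS^{r-2}\to GL_1(R)$ gives a twist
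$$\theta:M\xrightarrow{\ g\ }QS^r\to B^2GL_1(R).$$
Since $\theta\circ f$ is null-homotopic, $\Lambda$ carries a twisted microsheaf of rank one. Let $G$ be the twisted sheaf given by Theorem \ref{thm:quant}.

Consider the fibration over $S^r$ defined by $\theta\circ\alpha$, whose fiber is the space of objects of $\Calk$. It has the section $\alpha^*\overline{G}$, with value $\overline{G}_x$ at the base point. So its connecting map, from $\Omega S^r$ to the fiber, is null-homotopic. Looping once more, the composition
$$\Omega^2S^r\to GL_1(R)\to\mathrm{Aut}(\overline{G}_x)$$
is null-homotopic. It follows that
$$\widetilde{H}_*(\Omega^2S^r;\Bbbk)\to\pi_*R\to\pi_*Hom_{\Calk}(\overline{G}_x,\overline{G}_x)$$
is zero. But $y_0$ maps to the unit $y\in\pi_*R$. Hence $\overline{G}_x=0$, contradicting \eqref{eq:nonzero}.
\end{proof}

\section{Bases with Infinite Fundamental Group}

We now prove Theorem \ref{thm:criteria}(1). Suppose that the Legendrian there is chord-free. Let $N$ be the universal cover of $M$, let $\Gamma=\pi_1(M)$, and let $R=\bF_2$. From now on $\Lambda\subset T^{*,\infty}N$ denotes one component of the preimage of the Legendrian. It is compact, and $\Lambda_t\cap\gamma\Lambda=\varnothing$ for all $t\neq0$ and $\gamma\in\Gamma$.

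Let $G$ be the sheaf of Theorem \ref{thm:quant}. The antipodal Legendrian $-\Lambda$ is chord-free for the Hamiltonian $H^-(x,\xi)=H(x,-\xi)$, whose flow is conjugate to $\varphi_{-t}$ by the antipodal map. Marking the constructions for $H^-$ by a minus sign, put
$$G^-=\fib(DG\to T^-_\infty DG).$$
This sheaf is Fredholm, has singular support in $-\Lambda$, and satisfies $T^-_\infty G^-=0$. It is nonzero because $DG$ is not locally constant. Informally, $G$ records where the Reeb flow takes $\Lambda$ in the future, and $G^-$ records the past. We will place one lift of $\Lambda$ in the future of another.

\subsection{Choosing two ends}
Choose a compact connected domain $K\subset N$ with smooth boundary which contains the front of $\Lambda$, such that all components of $N\setminus K$ are unbounded. The sheaves $G$ and $G^-$ are locally constant on $N\setminus K$. A Fredholm sheaf with a zero stalk is constructible. So by Proposition \ref{prop:props}(3), each of them is nonzero on some component of $N\setminus K$.

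\begin{lemma}\label{lem:ends}
There are components $C,C'$ of $N\setminus K$ with $G|_C\neq0$ and $G^-|_{C'}\neq0$ and with the following property. For every compact $L\subset N$ there is $\gamma\in\Gamma$ such that $\gamma L\subset C\setminus L$ and $\gamma^{-1}L\subset C'\setminus L$.
\end{lemma}
\begin{proof}
The space $N$ has one, two or infinitely many ends. If it has one end, then $C=C'=N\setminus K$ works.

Suppose there are infinitely many ends. Choose any $C,C'$ on which $G,G^-$ are nonzero. We may assume that $L$ is connected and contains $K$. Take sequences $g_j,h_j\in\Gamma$ converging to ends of $C$ and $C'$ respectively, such that $g_j^{-1}$ and $h_j^{-1}$ converge to ends $e$ and $e'$. A group with infinitely many ends fixes none of them, by Stallings' theorem \cite{Geo}. Replacing $h_j$ by $h_jk$ for a suitable $k\in\Gamma$, we may therefore assume $e\neq e'$. Choose a compact connected $K'$ such that $e$ and $e'$ lie in different components $B$ and $B'$ of $N\setminus K'$. For large $j$, the connected set $g_j(N\setminus B)$ is disjoint from $L$ and contains $g_jK'\subset C$. So it lies in $C\setminus L$. Since $h_j^{-1}L\subset B'$ for large $j$, the element $\gamma=g_jh_j^{-1}$ satisfies $\gamma L\subset C\setminus L$. The other inclusion is symmetric.

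Suppose there are two ends. We may take $K$ so large that $N\setminus K$ has two components $C_\pm$. Large powers of an element of infinite order show that both $(C_+,C_-)$ and $(C_-,C_+)$ have the required translation property. The only case to exclude is thus that $G$ and $G^-$ both vanish on the same component, say $C_-$.

In that case $G$ is constructible, and the locally constant sheaf $T^-_\infty DG$ vanishes on $C_-$, hence everywhere. So neither $G$ nor $DG=G^-$ has a nonzero morphism to a locally constant sheaf. By Verdier duality, $\Gamma_c(N,G)=0$ and $\Gamma(N,G)=0$. Consequently
$$\colim_{K'\text{ compact}}\Gamma(N\setminus K',G)=0.$$
Let $\mathscr{H}^j$ be the lowest nonzero cohomology sheaf of the bounded complex $G|_{C_+}$. Since $\Gamma$ is virtually cyclic, $N$ is simply connected at each end \cite{Geo}. Hence the local system $\mathscr{H}^j$ is trivial on a neighbourhood of the end of $C_+$. A nonzero section of it gives a nonzero class of degree $j$ in the colimit, a contradiction.
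\end{proof}

\subsection{Tensoring two distant lifts}
\begin{proof}[Proof of Theorem \ref{thm:criteria}(1)]
Take $C,C'$ as in Lemma \ref{lem:ends}. Choose $x\in C$ and $x'\in C'$, and nonzero classes $v\in H^*(G_x)$ and $v'\in H^*(G^-_{x'})$. By Proposition \ref{prop:props}(2), for some $t$ these classes come from the stalks of $W_t$ and $W_t^-$. Both of these sheaves are supported in $K_t$. Apply Lemma \ref{lem:ends} to $L=K\cup K_t\cup\{x,x'\}$ to obtain $\gamma$.

The open set $O=C\cap\gamma C'$ contains $x$ and $\gamma x'$, and misses the fronts of $\Lambda$ and $\gamma\Lambda$. The set $N\setminus C$ is connected, contains $K\subset\gamma C'$ and misses $\gamma K$. So it lies in $\gamma C'$, that is, $C\cup\gamma C'=N$. Since $H_1(N)=0$, the Mayer--Vietoris sequence shows that $O$ is connected.

Write $G_1=G$ and $G_2=\gamma G^-$, and set
$$S=G_1\otimes DG_2.$$
Near every point one of the two factors is locally constant. Hence $SS^\infty(S)\subset\Lambda\cup\gamma\Lambda$.

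The sheaf $DG_2$ is locally constant near $K_t$, so $W_t\otimes DG_2$ has singular support in $\Lambda\cup\Lambda_t$. Apply Proposition \ref{prop:push} to it. We obtain a sheaf $F_1$ with $SS^\infty(F_1)\subset\Lambda$, and the natural map to $S$ factors as
$$W_t\otimes DG_2\to F_1\xrightarrow{\ a_1\ }S.$$
Apply the same argument, for $H^-$, to the natural map $DG_1\otimes\gamma W^-_t\to DG_1\otimes G_2\to DS$. We obtain $F_2$ with $SS^\infty(F_2)\subset-\gamma\Lambda$ and a factorization
$$DG_1\otimes\gamma W_t^-\to F_2\xrightarrow{\ a_2\ }DS.$$

The sheaf $DF_2$ has singular support in $\gamma\Lambda$. By Propositions \ref{prop:push}(2) and \ref{prop:props}(2),
$$Hom(F_1,DF_2)\simeq Hom(W_t\otimes DG_2,DF_2)\simeq Hom(W_t,\sHom(DG_2,DF_2))=0,$$
because $\sHom(DG_2,DF_2)$ is locally constant near $K_t$. Therefore the pairing $F_1\otimes F_2\to S\otimes DS\to R$ induced by $a_1$ and $a_2$ is zero.

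Over $O$ the sheaves $G_1,G_2,F_1,F_2$ are all locally constant, so $D$ acts on their stalks by linear duality. The images of $a_1$ and $a_2$ on cohomology sheaves are thus mutually orthogonal local subsystems of the cohomology of $S$ and $DS$. At $x$, the image of $a_1$ contains $v\otimes H^*((G_2)_x)^\vee$. Transport along a path in $O$ from $x$ to $\gamma x'$ respects the tensor product. So at $\gamma x'$ the image of $a_1$ contains
$$\tilde v\otimes H^*((G_2)_{\gamma x'})^\vee$$
for some $\tilde v\neq0$. At the same point, the image of $a_2$ contains
$$H^*((G_1)_{\gamma x'})^\vee\otimes\gamma v'.$$
These two subspaces pair nontrivially. This contradiction proves the theorem.
\end{proof}

\section{Examples and Applications}\label{sec:app}

\subsection{Legendrian spheres}
\begin{proof}[Proof of Theorem \ref{thm:sphere}]
The Legendrian $\Lambda$ is simply connected. If $\pi_1(M)$ is infinite, then Theorem \ref{thm:criteria}(1) applies. Otherwise we lift $\Lambda$ to the universal cover, and so assume that $M$ is simply connected. If $n=3$, then $M\simeq S^3$ and Theorem \ref{thm:elliptic} applies.

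Let $n\geq4$. Then $\Lambda$ has Maslov data, since $H^1(\Lambda;\bZ)$ and $H^2(\Lambda;\bF_2)$ vanish. Let $r>0$ be minimal with $H_r(M;\bQ)\neq0$. By the rational Hurewicz theorem this group is spanned by spherical classes. Poincar\'e duality gives $H_{n-1}(M;\bQ)=0$, so $r\neq n-1$ and $H_r(\Lambda;\bQ)=0$. Now Theorem \ref{thm:criteria}(2) applies.
\end{proof}

The same division into cases proves the following.

\begin{corollary}
Over any closed $M$, a closed Legendrian with Maslov data and null-homotopic front projection has a Reeb chord.
\end{corollary}

\subsection{Homogeneous spaces and three-manifolds}
Let $M$ be a homogeneous space or a biquotient of a compact Lie group $\mathsf{G}$. It has a metric of nonnegative curvature, so a finite cover is diffeomorphic to $T^d\times M'$ with $M'$ closed and simply connected \cite{CG}. There is a principal bundle $\mathsf{G}\to M$ with compact structure group $\mathsf{K}$. It gives a fibration of $\Omega M'$ over a cover of the identity component of $\mathsf{K}$, whose fiber is the identity component of $\Omega\mathsf{G}$. The base has finite dimensional homology, and the homology of the fiber grows polynomially by Bott's theorem. The Serre spectral sequence then verifies the hypothesis of Theorem \ref{thm:elliptic}. Thus the chord conjecture holds for all Legendrians in the cosphere bundles of spheres, projective spaces, Grassmannians, flag manifolds, compact Lie groups and their products.

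We end with a consequence in dimension five. For aspherical Legendrians it is essentially contained in \cite{Zhou}.

\begin{corollary}
If $M$ is a closed $3$-manifold which is not aspherical, then every closed Legendrian in $T^{*,\infty}M$ has a Reeb chord.
\end{corollary}
\begin{proof}
By the prime decomposition, geometrization and residual finiteness, $M$ has a finite cover which is $S^3$, or is $S^1\times S^2$, or has two $S^1\times S^2$ summands. In the first two cases use Theorem \ref{thm:elliptic}. In the third, spherical classes span a subspace of $H_2$ of rank at least two, while $H_2$ of a connected Legendrian surface has rank at most one. So Theorem \ref{thm:criteria}(2) applies with $r=2$.
\end{proof}

\end{document}
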